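\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\bx}{\mathbf x}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ls}{\lesssim}
\newcommand{\wn}[1]{[\![#1]\!]}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Leading term geometric optics with grazing rays and shadow boundary layers for the compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify weakly nonlinear geometric optics for a plane sound wave diffracted by a rigid, strictly convex obstacle, for the two-dimensional compressible Euler equations. On any time interval where the profiles remain regular, the exact solution exists and its gradient is bounded independently of the wavelength $\eps$. Away from the two grazing points it is approximated in $L^\infty$ by an incident wave, a reflected wave, and a layer of width $\sqrt\eps$ along the shadow boundary. The layer solves the Khokhlov--Zabolotskaya equation with step data. Earlier justifications of nonlinear geometric optics at diffractive points treated semilinear equations in energy norms.
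\end{abstract}

\tableofcontents

\section{Introduction}

Let $K\subset\R^2$ be a compact convex set whose boundary is smooth and has curvature $\kappa>0$. In $\Omega=\R^2\setminus K$ we study highly oscillatory solutions of the isentropic Euler equations
\begin{equation}\label{euler}
\D_t\rho+\operatorname{div}(\rho v)=0,\qquad \D_tv+v\cdot\nabla v+\rho^{-1}\nabla\Pi(\rho)=0,\qquad v\cdot n|_{\D K}=0 .
\end{equation}
Points are written $\bx=(x,y)$, the unit normal $n$ points into $\Omega$, and $\gamma(s)=(\gamma_1,\gamma_2)$ parametrizes $\D K$ by arclength. The pressure law $\Pi$ is smooth, the sound speed $c=\sqrt{\Pi'}$ is normalized by $c(1)=1$, and $\mu:=1+\Pi''(1)/2$.

Leading term expansions for quasilinear boundary problems were justified by Coulombel, Gu\`es and Williams \cite{CGW} and by Hernandez \cite{He}. In those papers the boundary is flat and no ray is tangent to it. A plane wave meeting a bounded obstacle always has tangent rays, and they cast a shadow. Our purpose is to justify the expansion in this situation.

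\subsection{The problem and its reformulations}

\subsubsection{The incident wave}

Fix a real $F\in C^\infty(\R\times\T)$ with mean zero in $\theta\in\T=\R/2\pi\mathbb Z$, supported in $\tau_0\le\tau\le\tau_1$, where $-\tau_0<\min_Kx$. With $e_1=(1,0)$, we prescribe at $t=0$
\begin{equation}\label{data}
v=\eps F(-x,-x/\eps)\,e_1,\qquad \int_1^\rho c(\rho')\frac{d\rho'}{\rho'}=v_1 .
\end{equation}
Without the obstacle the solution is a simple wave $v=\eps I^\eps(t-x,x,(t-x)/\eps)e_1$, whose profile $I^\eps(\tau,x,\theta)$ is given implicitly by
\[
I^\eps=F\big(\tau+t(c+v_1-1),\ \theta+t(c+v_1-1)/\eps\big),\qquad t=\tau+x .
\]
Here $c+v_1-1=\eps\mu I^\eps+O(\eps^2)$. Hence $I^\eps=I+O(\eps)$ with all derivatives, where
\begin{equation}\label{burgers}
\D_xI=\mu I\D_\theta I,\qquad I|_{\tau+x=0}=F .
\end{equation}
This is valid on compact subintervals of $0\le t<T_i:=1/\max(\mu\D_\theta F)$.

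\subsubsection{The reflected wave and the shadow boundary layer}

On $\D K$ put $a=-e_1\cdot n$ and $e=e_1+2an$. The function $a$ vanishes simply at the two \emph{grazing points} $\bx_\pm=(x_\pm,y_\pm)$, where $y_-<y_+$. The half-lines $\Sigma_\pm=\bx_\pm+[0,\infty)e_1$ form the \emph{shadow boundary}. They enclose the \emph{shadow}. The rest of $\overline\Omega$ is the \emph{lit region}, and $H$ is its indicator function.

Each lit point is uniquely $\bx=\gamma(s)+\ell e(s)$ with $a(s)>0$ and $\ell\ge0$. Indeed $\gamma(s)$ is the minimizer over $K$ of the convex function $\bx'\mapsto x'+|\bx-\bx'|$. The minimum $\psi=\gamma_1+\ell$ is the reflected phase, and $\nabla\psi=e$. The coordinates $(s,\ell)$ have Jacobian $J=a+2\kappa\ell$, and $\Delta\psi=\D_\ell J/J$. The reflected profile is
\begin{equation}\label{B0}
B_0(\tau,\bx,\theta)=(a/J)^{1/2}I(\tau,\gamma_1+z,\theta),\qquad z=\int_0^\ell(a/J)^{1/2}d\ell'\le\ell ,
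\end{equation}
extended by zero to the shadow.

Along $\Sigma_\pm$ we need a profile $P_\pm(\tau,x,\zeta,\theta)$, where $\zeta\in\R$ stands for $\pm(y-y_\pm)/\sqrt\eps$. It has mean zero in $\theta$ and solves the Khokhlov--Zabolotskaya (KZ) problem
\begin{equation}\label{KZ}
\D_xP-\tfrac12\D_\theta^{-1}\D_\zeta^2P=\mu P\D_\theta P\quad(x>x_\pm),\qquad P|_{x=x_\pm}=\mathbf 1_{\zeta>0}\,I .
\end{equation}

\begin{defn}
A solution of \eqref{KZ} on $\{\tau+x\le T\}$ is \emph{regular} if $P,\D_\tau P,\D_\theta P$ are bounded and $P-\mathbf 1_{\zeta>0}I$ is continuous in $x\ge x_\pm$ with values in $L^2(d\tau\,d\zeta\,d\theta)$. The \emph{breaking time} $T_*$ is the supremum of the $T<T_i$ for which both problems \eqref{KZ} have regular solutions.
\end{defn}

Regular solutions are unique, by the $L^2$ estimate for the difference of two of them.

\subsubsection{The main theorem and the singular system}

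\begin{theo}\label{main}
There is $\eta>0$ with the following property. Let $T<T_*$. For small $\eps$, problem \eqref{euler}--\eqref{data} has a smooth solution on $[0,T]\times\overline\Omega$, and
\[
|(\rho-1,v)|\le C\eps,\qquad |\nabla_{t,\bx}(\rho,v)|\le C .
\]
Set
\[
p_i=I\Big(t-x,x,\frac{t-x}\eps\Big),\quad p_r=B_0\Big(t-\psi,\bx,\frac{t-\psi}\eps\Big),\quad p_\pm=P_\pm\Big(t-x,x,\pm\frac{y-y_\pm}{\sqrt\eps},\frac{t-x}\eps\Big).
\]
There is $d_0=d_0(K)>0$ such that, for every $d>0$ and uniformly in the indicated regions,
\begin{align}
\eps^{-1}(\rho-1,v)&=Hp_i\,(1,e_1)+p_r\,(1,e)+O(\eps^\eta)&&\text{if }\operatorname{dist}(\bx,\Sigma_+\cup\Sigma_-)\ge d,\label{outer}\\
\eps^{-1}(\rho-1,v)&=p_\pm\,(1,e_1)+p_r\,(1,e)+O(\eps^\eta)&&\text{if }x\ge x_\pm+d,\ |y-y_\pm|\le d_0 .\label{inner}
\end{align}
Moreover $T_*\to\infty$ as $\|F\|_{C^6}\to0$ with $\tau_0,\tau_1$ fixed.
\end{theo}

\begin{rem}
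The first part requires no smallness of $F$. The last assertion shows that the theorem covers the complete passage of the wave over the obstacle, at amplitudes for which the nonlinearity acts at leading order. The proof also gives an approximation that is uniform at the grazing points. We do not treat three space dimensions or grazing of higher order.
\end{rem}

The flow is irrotational. Let $\varphi^{\theta_0}$ be its potential when $F(\tau,\theta)$ is replaced by $F(\tau,\theta+\theta_0)$. In the manner of the singular systems of \cite{JMR,W2}, we work with $\varphi(t,\bx,\theta)=\varphi^{\theta-t/\eps}(t,\bx)$. Put
\[
D=\D_t+\eps^{-1}\D_\theta,\qquad \D=(D,\nabla),\qquad \Box=D^2-\Delta .
\]
By Bernoulli's law, $\rho-1=-D\varphi+O(|\D\varphi|^2)$ and $c^2=1-\Pi''(1)D\varphi+O(|\D\varphi|^2)$ are smooth functions of $\D\varphi$. The problem becomes
\begin{equation}\label{pot}
\cE(\varphi):=D^2\varphi+2\nabla\varphi\cdot\nabla D\varphi+\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-c^2\Delta\varphi=0,\qquad \D_n\varphi=0 .
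\end{equation}

\subsection{Role of grazing rays and the resulting layers}

Linear diffraction by a convex obstacle is classical; see Fock \cite{Fo} and Melrose--Taylor \cite{MT}. Nonlinear oscillations near a diffractive point were treated by Cheverry \cite{Ch} and Dumas \cite{D1}. The most general results we know are those of Wang and Williams \cite{WW1,WW2}, who allow any dimension and any order of grazing. They consider semilinear equations with globally Lipschitz nonlinearities and prove convergence in $H^1$. Semilinear diffraction of conormal waves is studied in \cite{MSZ}. For flat boundaries, Williams \cite{W1} constructed semilinear glancing layers, and Kilque \cite{Ki} constructed quasilinear multiphase profiles.

Hunter \cite{Hu} derived the KZ equation formally near singular rays such as $\Sigma_\pm$. Dumas \cite{D2} justified light--shadow transitions created by initial data in free space. To our knowledge, Theorem \ref{main} is the first justification of geometric optics past a diffractive point for a quasilinear equation.

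The layer carries vanishing energy, so it can be ignored in energy norms. A quasilinear problem needs pointwise gradient bounds, and there the layer contributes at order one. So does the region of size $\eps^{1/3}\times\eps^{2/3}$ around each grazing point. In that region we use a truncated form of Fock's solution. It supplies the KZ equation with data close to a step, and the $L^2$ Sobolev norms of a step miss $L^\infty$ by a logarithm. We recover $L^\infty$ bounds by commuting with the scaling vector field, in the spirit of \cite{Kl}.

\subsection{Use of spectral cluster bounds in the error analysis}

The usual stability argument \cite{Gu} needs an error $o(\eps)$ in $L^2$, relative to the amplitude, in two dimensions. We avoid an expansion of that accuracy. Estimates for \eqref{pot} commute with both $\D_t$ and $\D_\theta$. Consequently the $k$th harmonic of the error is, at each time, a quasimode of the Neumann Laplacian at frequency $|k|/\eps$. Spectral cluster bounds \cite{SS} then show that an error $O(\eps^{1/2+\delta})$ suffices. Our construction reaches this accuracy except in two small discs, where a local energy estimate supplies the missing factor.

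\section{Profile equations: solution and error analysis}

\subsection{The model equation}

Fix $T<T'<T_*$. Profiles are considered for $t\le T'$, and vanish unless $\tau_0\le\tau\le\tau_1$. By finite propagation speed we may replace $\overline\Omega$ by the compact manifold
\[
M=\big([-L_0,L_0]\times(\R/2L_0\mathbb Z)\big)\setminus\operatorname{int}K,
\]
with $L_0$ large and with the slip condition also at $x=\pm L_0$. Fix $t_1>0$ such that the incident wave stays at a positive distance from $K$ for $t\le t_1$.

Let $\Gamma=(\D_t,\D_\theta)$, which acts on profiles as $(\D_\tau,\D_\theta)$. Define
\[
\|w\|_m=\sum_{|\alpha|+j\le m}\|\Gamma^\alpha(\eps\nabla)^jw\|_{L^2((0,T')\times M\times\T)},
\]
and define $|w|_m$ in the same way with $L^\infty$. Rescale $\bx$ by $\eps$. Then the Moser inequalities hold uniformly in $\eps$, and so do
\begin{gather}
\|w\|_j\ls\|w\|_0^{1-j/m}\|w\|_m^{j/m},\qquad |w|_j\ls|w|_0^{1-j/m}|w|_m^{j/m},\qquad |w|_j\ls\eps^{-1}\|w\|_{j+3},\label{interp}\\
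\|(\eps\nabla)^{j+2}w\|_0\ls\sum_{i\le j}\|(\eps\nabla)^i\eps^2\Delta w\|_0+\|\eps\nabla w\|_0\qquad\text{if }\D_nw=0 .\label{ell}
\end{gather}

Let $\delta>0$ be a small absolute constant, and put
\[
\beta=\eps^{1/3-\delta},\qquad x_0=\eps^{3/10}.
\]
We write $\eps^{b-}$ for $\eps^{b-C\delta}$, with $C$ independent of $\delta$ and of the index $m$. \emph{Negligible} means $O(\eps^\infty)$ with all derivatives. Fourier series are written $w=\sum w_ke^{-ik\theta}$. We fix $\chi\in C^\infty(\R;[0,1])$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$.

In Section \ref{sec:error} a change of unknown reduces \eqref{pot}, up to acceptable errors, to the Westervelt-type equation
\[
\cM(p):=\eps\Box p-\mu\D_\theta^2(p^2)=0,\qquad \D_np=0,
\]
for $p$ of mean zero in $\theta$. From now on $p_i=I(t-x,x,\theta-x/\eps)$. Sections \ref{sec:refl}--\ref{sec:glue} prove the following.

\begin{prop}\label{approx}
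There is a real function $p$ of mean zero, with $\D_np=0$ and $p=p_i$ for $t\le t_1$, such that for all $m$
\[
|p|_m\ls1,\qquad \cM(p)=f_1+f_2,\qquad \|f_1\|_m\ls\eps^{1/2+\delta},\qquad \|f_2\|_m\ls\eps^{19/40-\delta}.
\]
Here $f_2$ has mean zero, vanishes for $t\le t_1$, and is supported within distance $4x_0$ of $\bx_\pm$.
\end{prop}

\subsection{The reflected profile and its corrector}\label{sec:refl}

Define $\chi_\beta$ on $\D K$ to be $\chi((x-x_\pm)/\beta)$ near $\bx_\pm$, to be $1$ on the rest of the arc $a>0$, and $0$ elsewhere. Let $\cS$ be the class of families $b(\tau,s,\ell,\theta)$ of mean zero, supported in $s\in\operatorname{supp}\chi_\beta$, for which all $(a\D_s)^i(J\D_\ell)^j\Gamma^\alpha b$ are bounded uniformly in $\eps$. On this support $\eps/a^3\ls\eps^{3\delta}$.

We have $e\cdot\nabla=\D_\ell$ and $e^\perp\cdot\nabla=\pm J^{-1}(\D_s-\gamma_1'\D_\ell)$. So on $\cS$ these two derivatives cost factors $1/J$ and $1/(aJ)$, and $\Delta=\D_\ell^2+(\Delta\psi)\D_\ell+(e^\perp\cdot\nabla)^2$ costs $(aJ)^{-2}$. Since $e\cdot e_1=1-2a^2$, the derivative $\D_x$ costs $1/J$. Functions on $\D K$ are regarded as functions of $(t-x,s,\theta-x/\eps)$.

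\begin{lem}\label{refl}
There is $B=(a/J)^{1/2}b$, with
\[
b\in\chi_\beta I(\tau,\gamma_1+\chi_\beta z,\theta)+\eps a^{-3}\cS,
\]
such that $r=B(t-\psi,\bx,\theta-\psi/\eps)$ satisfies $\cM(r)=O(\eps)$ and $\D_nr+\chi_\beta\D_np_i\in\eps a^{-4}\cS$.
\end{lem}

\begin{proof}
A computation gives
\[
\cM(r)=(a/J)^{1/2}\big(2\D_\theta\D_\ell b-\mu(a/J)^{1/2}\D_\theta^2b^2-\mathcal Db\big),\qquad \mathcal Db=\eps(J/a)^{1/2}\Delta B-2\eps\D_\tau\D_\ell b .
\]
The condition $\D_nr=-\chi_\beta\D_np_i$ reads, at $\ell=0$,
\[
\D_\theta b=\chi_\beta\D_\theta I+\eps\chi_\beta(\D_\tau-\D_x)I+\mathcal Bb,\qquad \mathcal Bb=(\eps/a)\D_nB-\eps\D_\tau b .
\]
The operator $\mathcal D$ maps $\cS$ into $\eps(aJ)^{-2}\cS$, and $\mathcal B$ maps $\cS$ into $\eps a^{-3}\cS$.

By \eqref{burgers}, $b_0=\chi_\beta I(\tau,\gamma_1+\chi_\beta z,\theta)\in\cS$ solves both equations without the terms containing $\eps$. For $j\ge1$ solve the linear transport equation
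\[
\D_\ell b_j-\mu(a/J)^{1/2}\D_\theta(b_0b_j)=\tfrac\mu2(a/J)^{1/2}\D_\theta\sum_{0<i<j}b_ib_{j-i}+\tfrac12\D_\theta^{-1}\mathcal Db_{j-1}.
\]
The datum is $\D_\theta b_j=\mathcal Bb_{j-1}$ at $\ell=0$, with $\eps\chi_\beta(\D_\tau-\D_x)I$ added when $j=1$. Commute with $a\D_s$ and $\Gamma$, integrate along characteristics using $\int J^{-2}d\ell\ls1/a$, and read the $\ell$ derivatives from the equation. This gives $b_j\in(\eps/a^3)^j\cS$. Take $b=\sum_{j\le j_0}b_j$ with $3\delta j_0\ge2$.
\end{proof}

The product of the incident and reflected waves is nonresonant. As in \cite{WW1} we remove it with a corrector,
\[
q=\sum_{k,l\neq0}q_{kl}\,e^{-ik(\theta-x/\eps)-il(\theta-\psi/\eps)},\qquad q_{kl}=\frac{\eps\mu(k+l)^2}{2kl\,a^2}\,I_k(t-x,x)B_l(t-\psi,\bx).
\]
It has mean zero, because $q_{k,-k}=0$.

\begin{lem}\label{corr}
We have $\|q\|_m\ls\eps^{2/3}$, $|q|_m\ls\eps^{1/3}$, $\D_nq\in\eps a^{-4}\cS$, and
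\[
\|\eps\Box q-2\mu\D_\theta^2(p_ir)\|_0\ls\eps^{1/2+3\delta/2}.
\]
\end{lem}

\begin{proof}
The coefficients have size $\eps a^{-2}(a/J)^{1/2}$ and decay rapidly in $k,l$. The area element is $J\,ds\,d\ell$. This gives the first two bounds.

When all derivatives in $\eps\Box$ fall on the exponential, they produce the factor $\eps^{-1}(|ke_1+le|^2-(k+l)^2)=-4kla^2/\eps$. These terms sum to $2\mu\D_\theta^2(p_ir)$. The other terms involve $\D_t$, $\D_x$, $\D_\ell$, $\Delta\psi$ or $\eps\Box$ applied to $q_{kl}$, and each costs at most $1/J$. Their squared norm is
\[
\ls\eps^2\iint_{a\gtrsim\beta}a^{-3}J^{-2}\,ds\,d\ell\ls\eps^2\beta^{-3}=\eps^{1+3\delta}.
\]

On $\D K$ we have $\psi=x$, so the exponential depends only on $k+l$. Its normal derivative produces the factor $ia(l-k)/\eps$, which is antisymmetric in $(k,l)$. Also $B\in\chi_\beta I+\eps a^{-3}\cS$ there. The contribution of $\chi_\beta I$ therefore sums to zero. What remains, including the terms $\D_nq_{kl}$, lies in $\eps a^{-4}\cS$.
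\end{proof}

\subsection{The linear problem at a grazing point}\label{sec:fock}

The next lemma is a truncated version of Fock's solution \cite{Fo}. In it $Z=Y+X^2/2$, and $\|\cdot\|$ is the norm of $L^2(\R_Y)$.

\begin{lem}\label{fock}
For each $R\ge1$ there is $A\in C^\infty(\R^2_{X,Y})$ with the following properties. All constants are independent of $R$.
\begin{enumerate}
\item[(a)] $|A|\ls1$, and $A=1$ for $X\le-2R$. Also $A\to1$ as $Y\to+\infty$. For $Z\le-1$, $A$ is a fixed smooth function of $X$ that vanishes for $X\ge1$.
\item[(b)] $G:=(2i\D_X+\D_Y^2)A$ vanishes for $Z\ge0$, and $(\D_Y+iX)A=iX\chi(X/R)$ on $Z=0$.
\item[(c)] For $|Z|\le1$ and all $\alpha,j$: $|\D^\alpha A|\ls R^{C(1+|\alpha|)}(1+X_+)^{-j}$.
\item[(d)] $\|Y^i\D_Y^{j+1}A\|\ls\langle X\rangle^iR^{C(1+i+j)}$.
\item[(e)] For $X\ge1$,
\[
\|A-\mathbf 1_{Y>0}\|\ls X^{1/4}+R^C,\quad \|Y(A-\mathbf 1_{Y>0})\|\ls XR^C,\quad \|(Y\D_Y+iX\D_Y^2)A\|\ls R^C .
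\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: construction for $Z\ge0$.} Write $A=e^{-iXZ+iX^3/6}u(X,Z)$. Then $G=0$ becomes $(2i\D_X+\D_Z^2+2Z)u=0$, and $\D_Y+iX$ becomes $\D_Z$. We use the convention $u=\int e^{-iX\xi}\hat u\,d\xi$. The constant $A=1$ corresponds to $u_0=e^{iXZ-iX^3/6}$, with $\hat u_0=V(\xi+Z)$, where $V(z)=2^{1/3}\mathrm{Ai}(-2^{1/3}z)$. Put
\[
W(z)=\mathrm{Ai}(2^{1/3}e^{-i\pi/3}z),\qquad \Theta(z)=\tfrac{2\sqrt2}3z^{3/2},\qquad m(\xi,Z)=\frac{W(\xi+Z)}{W'(\xi)}.
\]
Both $V$ and $W$ solve $w''+2zw=0$. In the closed upper half-plane $W'\ne0$ and $W\sim Cz^{-1/4}e^{i\Theta(z)}$, with the usual differentiable expansion. Hence $m$ is bounded for $\operatorname{Im}\xi\ge0$, $Z\ge0$, and holomorphic in $\xi$. Define
\[
u=u_0+u_1,\qquad \hat u_1=m\,\hat d,\qquad d(X)=-(1-\chi(X/R))\,iXe^{-iX^3/6}.
\]
Then (b) holds. By the Paley--Wiener theorem, $u_1=0$ for $X\le-2R$.

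\emph{Step 2: $u_1$ is bounded.} By nonstationary phase, $\hat d$ is bounded and rapidly decreasing on $\xi\le1$, uniformly in $R$. So this range contributes $O(1)$. For $\xi\ge1$, stationary phase at $X=\pm\sqrt{2\xi}$ gives $\hat d=\xi^{1/4}\sum_\pm b_\pm e^{\pm i\Theta(\xi)}$, where $b_\pm$ are symbols of order $0$, uniformly in $R$. We are left with two integrals $\int_1^\infty be^{i\Phi}d\xi$, where
\[
\Phi=-X\xi+\Theta(\xi+Z)\qquad\text{or}\qquad\Phi=-X\xi+\Theta(\xi+Z)-2\Theta(\xi).
\]
In each case $\Phi''$ has a fixed sign. Its size is comparable to $(\xi+Z)^{-1/2}$ in the first case and to $\xi^{-1/2}$ in the second. In both cases $|b|+\xi|b'|\ls(\xi+Z)^{-1/4}\ls|\Phi''|^{1/2}$.

Decompose dyadically, and let $\nu_j=2^j|\Phi''(2^j)|^{1/2}$. This sequence is comparable to one that grows at least geometrically. The $j$th piece is $O(\nu_j)$ trivially, and $O(1)$ by van der Corput's lemma. The function $\Phi'$ is monotone and unbounded. So $|\Phi'|\gtrsim2^j|\Phi''|$ on all but a bounded number of pieces, and those pieces are $O(1/\nu_j)$. The sum is bounded.

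\emph{Step 3: the strip $0\le Z\le1$.} Here $\D_\xi^j\D_Z^im=O(\langle\xi\rangle^{(i-j)/2})$. So the convolution kernel of $m$ has finite order, and is smooth and rapidly decreasing away from $0$. Since $|d^{(j)}|\ls\langle X\rangle^{1+2j}$, we obtain (c) for $X\le1$.

For $X\ge0$ split $d=-\D_Zu_0(X,0)+\chi(X/R)\D_Zu_0(X,0)$. The second term is supported in $X\le-1$, so its contribution decreases rapidly in $X$, with all derivatives and uniformly in $R$. The first term, together with $u_0$, contributes the function whose transform is
\[
\frac{V(\xi+Z)W'(\xi)-W(\xi+Z)V'(\xi)}{W'(\xi)} .
\]
The numerator solves $w_{ZZ}+2(\xi+Z)w=0$ with Cauchy data independent of $\xi$. The quotient therefore decays exponentially as $\xi\to-\infty$. For $\xi\ge1$ it equals $e^{-i\Theta(\xi)}b(\xi,Z)$ with $\D_\xi^j\D_Z^ib=O(\xi^{(i-j)/2})$. The phase $X\xi+\Theta(\xi)$ has derivative $X+\sqrt{2\xi}$. Integration by parts gives (c) for $X\ge0$.

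\emph{Step 4: extension.} Let $\vartheta(X)$ be smooth, equal to $1$ for $X\le0$ and to $0$ for $X\ge1$. Extend $A-\vartheta$ to $Z<0$ by Seeley's operator \cite{Se} in the variable $Z$, using only values in $0\le Z\le1$, and so that the extension vanishes for $Z\le-1$. This preserves boundedness and (c).

Now $G=2i\vartheta'$ for $Z\le-1$, so $\D_YG$ is supported in $-1\le Z\le0$, $X\ge-2R$. With $U(X)=e^{iX\D_Y^2/2}$, Duhamel's formula gives
\[
\D_YA=U(X)\Psi_1(X),\qquad \Psi_1(X)=\frac1{2i}\int_{-2R}^XU(-X')\D_YG(X')\,dX' .
\]
We have $U(X)Y=(Y+iX\D_Y)U(X)$. Hence (c) gives $\|Y^i\D_Y^j\Psi_1\|\ls R^{C(1+i+j)}$, and (d) follows. Also $\int\Psi_1dY=1-\vartheta(X)$, which completes (a).

For $X\ge1$ it follows that $A=U(X)(\mathbf 1_{Y>0}+\Psi)$, where $\|\Psi\|+\|Y\Psi\|\ls R^C$ by Hardy's inequality. By scaling, $\|(U(X)-1)\mathbf 1_{Y>0}\|=CX^{1/4}$ and $\|(U(X)-1)Y_+\|=CX^{3/4}$. Finally,
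\[
YA=U(X)(Y_++Y\Psi)-iX\D_YA,\qquad (Y\D_Y+iX\D_Y^2)A=U(X)Y\Psi_1 .
\]
This proves (e).
\end{proof}

We now work near $\bx_+$; the point $\bx_-$ is treated by reflecting $y$. Translate $\bx_+$ to the origin and absorb the resulting constants in $\tau$ and $\theta$. The boundary is $y=f(x)=-\kappa x^2/2+O(x^3)$, with $\kappa=\kappa(\bx_+)$. A profile $P(\tau,x,y,\theta)$ is identified with $P(t-x,x,y,\theta-x/\eps)$. Then, with $\zeta=y/\sqrt\eps$,
\begin{equation}\label{parax}
\eps\Box P=2\D_\theta LP+\eps(2\D_\tau\D_x-\D_x^2)P,\qquad L=\D_x-\tfrac12\D_\theta^{-1}\D_\zeta^2 .
\end{equation}
For $k>0$ let $A_k(x,y)=A(X,Y)$, where
\[
\omega=k/\eps,\qquad X=(\omega\kappa^2)^{1/3}x,\qquad Y=(\omega^2\kappa)^{1/3}y,\qquad R=(\omega\kappa^2)^{1/3}\beta .
\]
Let $A_{-k}=\overline{A_k}$, and define
\[
P^{\rm n}=\sum_{k\ne0}I_k(\tau,x)A_k(x,y)e^{-ik\theta}.
\]
By (a), all $\Gamma^\alpha P^{\rm n}$ are bounded, and $P^{\rm n}=I$ for $x\le-2\beta$. The $I_k$ decay rapidly and all our bounds are polynomial in $k$ and $1/\eps$. So the harmonics $|k|>\eps^{-\delta}$ contribute negligibly to the estimates below. For the others, $R=O(\eps^{0-})$.

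\subsection{Solution of the layer equation}\label{sec:kz}

Let $P^\eps$ solve
\begin{equation}\label{KZe}
LP^\eps=\mu P^\eps\D_\theta P^\eps\quad(x\ge x_0,\ \zeta\in\R),\qquad P^\eps=P^{\rm n}\quad\text{at }x=x_0 .
\end{equation}
Let $h=h(\zeta/\sqrt x)$ be a smooth step, equal to $0$ for $\zeta\le-\sqrt x$ and to $1$ for $\zeta\ge\sqrt x$. Put $\sigma=P^\eps-hI$, and introduce the operators
\[
S=2x\D_x+\zeta\D_\zeta,\qquad \Lambda=S-2xL=\zeta\D_\zeta+x\D_\theta^{-1}\D_\zeta^2 .
\]
They satisfy $LS=(S+2)L$ and $L\Lambda=\Lambda L$. At fixed $x$ define
\[
[w]_m=\sum_{|\alpha|\le m}\|\Gamma^\alpha w\|_{L^2(\{\tau<T'-x\}\times\R_\zeta\times\T)},\qquad \wn w_m=\sum_{i+j\le m}\Big[\Big(\frac\zeta{xN}\Big)^i\Big(\frac{\D_\zeta}N\Big)^jw\Big]_{m-i-j}.
\]
Here $N=\eps^{-1/6-C_0\delta}$, with $C_0$ a large absolute constant. Note that $xN^2\ge1$ for $x\ge x_0$. The variable $\tau$ is a parameter and its range shrinks with $x$, so it creates no bad boundary terms in energy estimates.

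\begin{lem}\label{KS}
If $w$ has mean zero, then
\[
|\Gamma^\alpha w|\ls x^{-1/4}[w]_{2|\alpha|+3}^{1/2}\big([w]_0+[\Lambda w]_0\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Extend $w$ in $\tau$ by reflections and take its Fourier transform in $(\tau,\theta)$, with dual variables $(\xi,k)$. Write $\hat w=Ug$, where $U=e^{ix\D_\zeta^2/2k}$. Then $\Lambda\hat w=U\zeta g'$. Split $g=g_1+g_2$ smoothly at $|\zeta|\approx\lambda=(x/|k|)^{1/2}$. With norms in $L^2(d\zeta)$, the dispersive estimate and the Sobolev inequality give
\[
|Ug_1|\ls\lambda^{-1}\|g_1\|_{L^1}\ls\lambda^{-1/2}\|g\|,\qquad |Ug_2|^2\ls\|g_2\|\|g_2'\|\ls\lambda^{-1}\|g\|(\|g\|+\|\zeta g'\|).
\]
Sum over $(\xi,k)$ by H\"older's inequality with exponents $2,4,4$.
\end{proof}

\begin{prop}\label{layer}
Let $K_I$ be the $C^6$ norm of $I$ for $t\le T'$.
\begin{enumerate}
\item[(i)] If $K_I$ is small, depending on $T'$, $\tau_0$, $\tau_1$, then \eqref{KZ} has a regular solution for $\tau+x\le T'$.
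\item[(ii)] Suppose \eqref{KZ} has a regular solution $P_+$ there. Then for small $\eps$ the solution $P^\eps$ exists on the same region, with $x\ge x_0$, and for all $\alpha,j,m$
\begin{gather}
[\sigma]_m\ls x^{1/4},\qquad |\Gamma^\alpha\D_\zeta^jP^\eps|\ls N^j,\qquad \wn\sigma_m\ls1,\qquad [\zeta\sigma]_m\ls xN^{1/2},\label{sig}\\
|\Gamma^\alpha(P^\eps-P_+)|\ls x^{-1/4}x_0^{1/16}.\label{conv}
\end{gather}
\end{enumerate}
\end{prop}

\begin{proof}
At $x=x_0$ we have $X\approx\eps^{-1/30}$, and $L^2(d\zeta)$ norms are comparable to $\eps^{1/12}$ times $L^2(dY)$ norms, up to powers of $k$. Moreover $\eps^{1/12-}\ll x_0^{1/4}$. So Lemma \ref{fock}(d),(e) and Hardy's inequality give, at $x=x_0$ and for $j\ge1$,
\begin{equation}\label{init}
[\sigma]_m+[\Lambda\sigma]_0\ls x_0^{1/4},\quad [\D_\zeta^jP^\eps]_m\ls\eps^\delta N^{j-1/2},\quad \wn\sigma_m\ls1,\quad [\zeta\sigma]_m\ls x_0N^{1/2}.
\end{equation}
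For $m=5$ and small $\eps$, the first constant is $O(K_I)$. The operator $\D_\theta^{-1}\D_\zeta^2$ is skew-adjoint. The energy method therefore gives a local solution, with $\sigma$ smooth and rapidly decreasing in $\zeta$. In Steps 1 and 2 we assume that $|\Gamma^\alpha P^\eps|\le K_0$ for $|\alpha|\le1$ on some interval $[x_0,x_1]$.

\emph{Step 1: $\Gamma$ derivatives.} We have
\begin{equation}\label{sigeq}
L\sigma=\mu\D_\theta\big((hI+\sigma/2)\sigma\big)+f_h,\qquad f_h=\mu(h^2-h)I\D_\theta I-[L,h]I .
\end{equation}
The function $f_h$ is $O(1/x)$ and is supported in $|\zeta|\le\sqrt x$. Apply Moser's commutator estimate in $(\tau,\theta)$ for each $\zeta$. This gives $\frac d{dx}[\sigma]_m\ls[\sigma]_m+x^{-3/4}$, hence $[\sigma]_m\ls x^{1/4}$ for every $m$.

Next, $Q=SP^\eps-hSI$ satisfies
\begin{align*}
LQ&=\mu\D_\theta\big(P^\eps Q+(P^\eps-I)hSI+(P^\eps)^2-hI^2\big)-[L,h]SI,\\
\Lambda\sigma&=Q-2x\mu\big(P^\eps\D_\theta P^\eps-hI\D_\theta I\big)-\Lambda(hI).
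\end{align*}
We estimate $Q$ in $L^2$ only. The terms in $LQ$ without $Q$ have norm $\ls[\sigma]_1+x^{1/4}$. Let $E(x)=x^{-1/4}([\sigma]_5+[Q]_0)$. Gronwall's lemma gives
\begin{equation}\label{gron}
E(x)\le e^{C(K_0,K_I)(x-x')}\big(E(x')+C(K_I)K_I\big)\quad(x_0\le x'\le x),\qquad E(x_0)\le C(K_I)K_I .
\end{equation}

The only term in $\Lambda\sigma$ that is nonlinear in $\sigma$ is $2x\mu\sigma\D_\theta\sigma$. By Lemma \ref{KS}, its norm is $\ls x^{3/4}[\sigma]_5^{3/2}([\sigma]_5+[\Lambda\sigma]_0)^{1/2}$. After Young's inequality and a second use of Lemma \ref{KS}, we get
\begin{equation}\label{closing}
x^{-1/4}[\Lambda\sigma]_0+\max_{|\alpha|\le1}\sup|\Gamma^\alpha P^\eps|\le\mathcal P(E(x),K_I).
\end{equation}
Here $\mathcal P$ is a polynomial with nonnegative coefficients, independent of $K_0$, and $\mathcal P(0,0)=0$. Lemma \ref{KS} now bounds all $\Gamma^\alpha P^\eps$.

\emph{Step 2: $\zeta$ derivatives and weights.} Use the variable $\zeta'=N\zeta$ and let $V=\D_{\zeta'}P^\eps$. Then $LV=\mu\D_\theta(P^\eps V)$. By \eqref{init}, all norms $\|V\|_{H^m}$ in $(\tau,\zeta',\theta)$ are initially $O(\eps^\delta)$. Any derivative of $P^\eps$ is either a pure $\Gamma$ derivative, which is bounded, or a derivative of $V$. Hence
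\[
\tfrac d{dx}\|V\|_{H^m}\ls(1+\|V\|_{L^\infty})\|V\|_{H^m}.
\]
For small $\eps$ all these norms stay $O(\eps^\delta)$. This gives the second bound in \eqref{sig}, and $[\D_\zeta\sigma]_m\ls N^{1/2}$. Then \eqref{sigeq} gives $\frac d{dx}[\zeta\sigma]_m\ls[\zeta\sigma]_m+N^{1/2}$, and the fourth bound follows.

Consider next any equation $Lw=\D_\theta(bw)+g$ with $b$ real and $|\Gamma^\alpha\D_\zeta^jb|\ls N^j$. The quantities $E_i=\sum_{j\le m-i}[\zeta^i(\D_\zeta/N)^jw]_{m-i-j}$ satisfy
\[
E_i'\ls E_i+NE_{i-1}+(xN)^i\wn g_m,\qquad E_{-1}=0 .
\]
Induction on $i$ gives
\begin{equation}\label{lin}
\wn{w(x)}_m\ls\wn{w(x_0)}_m+\int_{x_0}^x\wn{g}_m\,dx' .
\end{equation}
Applied to \eqref{sigeq}, this is the third bound in \eqref{sig}. In particular the solution can be continued past $x_1$.

\emph{Step 3: existence and convergence.} By \eqref{gron}, \eqref{closing} and a continuity argument, a bound on $E(x')$ gives uniform bounds on $[x',x'+\lambda]$. The length $\lambda>0$ depends only on that bound and on $K_I$. If $K_I$ is small, we may take $K_0=1$ and cover the whole range of $x$.

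Suppose uniform bounds hold up to $x_1$, and let $\eps'<\eps$. At $x=x_0(\eps)$, both $P^\eps$ and $P^{\eps'}$ are within $O(x_0^{1/4})$ of $hI$ in $[\cdot]_0$. The $L^2$ estimate gives $[P^\eps-P^{\eps'}]_0\ls x_0^{1/4}$ up to $x_1$. So $P^\eps$ converges to a regular solution of \eqref{KZ}, which proves (i). By interpolation $[P^\eps-P^{\eps'}]_m\ls x_0^{1/8}$. Lemma \ref{KS} then gives \eqref{conv} for the limit.

In case (ii) the limit is $P_+$, by uniqueness. By \eqref{conv}, the bound $K_0$ can then be chosen independent of $x_1$, once $\eps$ is small. By \eqref{gron}, so can the bound on $E(x_1)$. Thus the uniform bounds always extend a fixed distance beyond $x_1$, and they hold on the whole range.
\end{proof}

Part (i) proves the last assertion of Theorem \ref{main}.

\medskip\noindent\textbf{Interaction of the layer with the reflected wave.} Choose $d_0$ small, and consider $x\ge x_0$, $|y|\le2d_0$. Since $\gamma_1\approx-a$, $\gamma_2\approx-a^2$ and the ray has slope comparable to $a$, on the support of $r$ we have
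\[
y\approx a(x+a)\gtrsim\beta x,\qquad J\approx x+a .
\]
In particular $\sigma=P^\eps-I$ there. We have $\D_y\psi=O(a)$, $\D_x(\psi-x)=-2a^2$ and $a^2J\gtrsim\eps$. So, as a profile in $(\tau,x,y,\theta)$,
\begin{equation}\label{rb}
|\Gamma^\alpha\D_x^i\D_y^jr|\ls(a/J)^{1/2}(a^2/\eps)^i(a/\eps)^j,\qquad a\ls y/x .
\end{equation}
Let $g=\mu\D_\theta(r\sigma)$, cut off smoothly in $d_0\le|y|\le2d_0$. By \eqref{sig} and \eqref{rb}, $\wn g_m\ls1$ for all $m$. Also $|\Gamma^\alpha r|\ls(x\beta)^{-1/2}y/x$, so the last bound in \eqref{sig} gives
\[
[g]_0\ls(x\beta)^{-1/2}(\eps N)^{1/2}=x^{-1/2}\eps^{1/4-}.
\]
By interpolation, which is uniform because $xN^2\ge1$, we get $\wn g_m\ls x^{-1/2}\eps^{1/4-}$. Define $P'$ by
\[
LP'=\mu\D_\theta(P^\eps P')+g,\qquad P'|_{x=x_0}=0 .
\]
By \eqref{lin} and the Sobolev inequality,
\begin{equation}\label{Pp}
\wn{P'}_m\ls\eps^{1/4-},\qquad |\Gamma^\alpha P'|\ls\eps^{1/6-}.
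\end{equation}
Differentiating the equations for $\sigma$ and $P'$ gives
\begin{equation}\label{xder}
\wn{\D_x^i\sigma}_m+\wn{\D_x^iP'}_m\ls N^{2i}.
\end{equation}
It follows that $\sigma$ and $P'$ are negligible where $|y|\ge\eps^{1/2-\delta}Nx=\eps^{1/3-}x$. Since $x\ge x_0\gg\eps^{1/3-}$, this region contains both $\D K$ and the set $|y|\ge d_0$.

\subsection{The expansion for the approximate solution}\label{sec:glue}

\begin{proof}[Proof of Proposition \ref{approx}]
For $|y|\le2d_0$ put
\[
P=\big(1-\chi(-x/x_0)\big)P^{\rm n}+\chi(-x/x_0)(P^\eps+P').
\]
For $|y|\ge d_0$ the difference $P-HI$ is negligible in $\overline\Omega$. Cut this difference off there, do the same near $\Sigma_-$, and set $P=Hp_i$ elsewhere. This defines a smooth $P$ on $M$. By Lemma \ref{fock}, \eqref{sig}, \eqref{Pp} and \eqref{xder},
\begin{equation}\label{Pb}
|P|_m\ls1,\qquad \eps\nabla P=-e_1\D_\theta P+O(\eps^{1/4-})\ \text{ in }|\cdot|_m .
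\end{equation}
We take
\[
p=P+r+q+p_\flat,
\]
where $p_\flat$ is a boundary correction defined in Step 3. Then
\begin{equation}\label{split}
\cM(p)=f_P+\cM(r)+\big(\eps\Box q-2\mu\D_\theta^2(p_ir)\big)+\eps\Box p_\flat-\mu\D_\theta^2\big((q+p_\flat)(2P+2r+q+p_\flat)\big),
\end{equation}
with $f_P=\eps\Box P-\mu\D_\theta^2(P^2+2r(P-p_i))$. Where $P=Hp_i$, we have $f_P=O(\eps)$ by \eqref{burgers} and \eqref{parax}.

\emph{Step 1: $f_P$ for $x\ge2x_0$.} Up to negligible terms,
\[
f_P=\eps(2\D_\tau\D_x-\D_x^2)P-\mu\D_\theta^2(P'^2+2rP').
\]
Passing from $d\zeta$ to $dy$ multiplies $L^2$ norms by $\eps^{1/4}$. By \eqref{xder}, the first term has norm $\ls\eps+\eps^{5/4}N^4\ls\eps^{7/12-}$. By \eqref{Pp} and $|\Gamma^\alpha r|\ls x^{-1/2}(y/x)^{1/2}$, the second has norm $\ls\eps^{2/3-}$.

\emph{Step 2: $f_P$ for $-2\beta\le x\le2x_0$.} Fix $x$. Norms in this step are in $L^2(d\tau\,dy\,d\theta)$ over $\overline\Omega$, with any number of $\Gamma$ derivatives. By Lemma \ref{fock}(a),(d),(e),
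\[
P^{\rm n}-HI=O\big((\eps x_0)^{1/4}+\eps^{1/3-}\big)=O(\eps^{13/40}).
\]
In $\overline\Omega$ we have $Z\ge-C\omega^{-1/3}|X|^3$, and $G$ vanishes to infinite order at $Z=0$. So $G$ is negligible there, by (c). It is also negligible for all $y$ when $x\ge x_0$. Hence
\[
LP^{\rm n}=\sum(\D_xI_k)A_ke^{-ik\theta}+\text{negligible}=\mu HI\D_\theta I+O(\eps^{13/40}).
\]
For $x_0\le x\le2x_0$, \eqref{sig} and \eqref{Pp} give the same two estimates for $P^\eps+P'$. Both functions satisfy them on the whole line $y\in\R$, and they agree at $x_0$. Thus $P^\eps+P'-P^{\rm n}=O(x_0\eps^{13/40})$, which compensates for the derivative of $\chi(-x/x_0)$. The last term of \eqref{parax} is $O(\eps^{7/12-})$ here too.

The leading terms in $f_P$ cancel, so $f_P=O(\eps^{13/40})$ for each $x$. Integration in $x$ gives the bound $x_0^{1/2}\eps^{13/40}=\eps^{19/40}$. For $|y|\ge2x_0$ the difference $P-HI$ is negligible, so $f_P=O(\eps)$ there.

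\emph{Step 3: the boundary condition.} Write $\D_n(P+r+q)=g_1+g_2$ on $\D K$, where $g_2=\D_nP-\chi_\beta\D_np_i$. By Lemmas \ref{refl} and \ref{corr}, $g_1\in\eps a^{-4}\cS$.

Near $\bx_+$, $g_2$ vanishes for $x\le-2\beta$ and is negligible for $x\ge x_0$. In between, its $k$th harmonic is $(1+f'^2)^{-1/2}$ times
\[
I_k\big((\D_y-i\omega f')A_k+i\omega f'\chi_\beta\big)-f'(\D_x-\D_\tau)(I_kA_k)+f'\chi_\beta(\D_x-\D_\tau)I_k .
\]
The large bracket equals
\[
(\omega^2\kappa)^{1/3}\big((\D_Y+iX)A-iX\chi(X/R)\big)+O(\omega x^2)(A-\chi_\beta).
\]
Its first part vanishes at $Z=0$, while $Z=O(\omega^{-1/3}|X|^3)$ on $\D K$. By Lemma \ref{fock}(c), $g_2$ therefore has size $\eps^{-1/3-}$ and decreases rapidly in $|x|/\beta$. Each $s$ derivative costs $\eps^{-1/3-}$.

Let $\nu$ be the distance to $K$ and $\hat a=(a^2+\beta^2)^{1/2}$. Extend $g=g_1+g_2$ as a constant along normals, and put
\[
p_\flat=-\nu\,\chi(\nu\hat a/\eps-3)\,g .
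\]
Then $\D_np=0$, $|p_\flat|_m\ls\eps^{1/3-}$ and $\|p_\flat\|_m\ls\eps^{2/3}$.

We have $\Delta=\D_\nu^2+(1+\kappa\nu)^{-2}\D_s^2$ plus first order terms. On profiles, $\D_s$ acts as $\D_s-\gamma_1'D$, and $\gamma_1'^2=1-a^2$. So the terms $D^2$ in $\Box$ cancel up to $O(a^2+\nu)D^2$. On the support of $p_\flat$, $\nu\ls\eps/\hat a\ls\hat a^2$. Thus $\eps\Box p_\flat$ is bounded by $\hat a$ times the size of $g$, with a loss $\eps^{0-}$ for $g_2$, on a layer of width $\eps/\hat a$. The part due to $g_1$ has squared norm
\[
\ls\eps^3\int\hat a^{-7}ds\ls\eps^{1+6\delta}.
\]
The part due to $g_2$ has squared norm $\ls\eps^{1-}$, and is negligible beyond distance $x_0$ from $\bx_\pm$.

\emph{Step 4: conclusion.} The last term of \eqref{split} is $O(\eps^{2/3})$ in $\|\cdot\|_0$. Let $f_2$ be $\cM(p)$ times a cutoff equal to $1$ within $3x_0$ of $\bx_\pm$ and to $0$ beyond $4x_0$. Let $f_1=\cM(p)-f_2$. By Lemmas \ref{refl} and \ref{corr} and Steps 1--3,
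\[
\|f_1\|_0\ls\eps^{1/2+3\delta/2},\qquad \|f_2\|_0\ls\eps^{19/40}.
\]
Since $|p|_m\ls1$, we have $\|f_j\|_m\ls\eps^{-1}$ for every $m$. Now apply \eqref{interp}.
\end{proof}

\subsection{Error analysis}\label{sec:error}

We use the following case of \cite{SS}. Let $\pi_j$ be the spectral projector of $\sqrt{-\Delta}$ onto $[j,j+1)$, with Neumann conditions, on the compact two-dimensional manifold with boundary $M$. Then
\begin{equation}\label{cluster}
\|\pi_ju\|_{L^\infty(M)}\ls(1+j)^{1/2}\|u\|_{L^2(M)}.
\end{equation}

\begin{lem}\label{sup}
If $w$ has mean zero, $\D_nw=0$ and $2\le\varrho\le1/\eps$, then
\[
|w|_0\ls\eps^{-1/2}\big(\varrho^{1/2}\|w\|_5+\varrho^{-1/2}\|\eps\Box w\|_5\big).
\]
\end{lem}

\begin{proof}
Let $\lambda=|k|/\eps$. Sum \eqref{cluster} by the Cauchy--Schwarz inequality, separately over $|j-\lambda|\le\varrho$ and $|j-\lambda|>\varrho$. At each time this gives
\[
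\|w_k\|_{L^\infty}\ls\lambda^{1/2}\big(\varrho^{1/2}\|w_k\|_{L^2}+\varrho^{-1/2}\lambda^{-1}\|(\Delta+\lambda^2)w_k\|_{L^2}\big).
\]
Now $(\Delta+\lambda^2)w_k=\D_t^2w_k-2i(k/\eps)\D_tw_k-(\Box w)_k$. Apply the Sobolev inequality in $t$ and sum over $k$.
\end{proof}

The next estimate uses a multiplier of Morawetz type.

\begin{lem}\label{local}
Let $f$ have mean zero, vanish for $t\le t_1$, and be supported within $4x_0$ of $\bx_\pm$. Let $w$ solve $\eps\Box w=f$, $\D_nw=0$, with $w=0$ for $t\le t_1$. Then $\|w\|_m\ls x_0^{1/2}\|f\|_{m+2}$.
\end{lem}

\begin{proof}
By linearity we may consider one grazing point, at $s=0$. Put $\mathcal F=f/\eps$ and $E=\sup_t\|\D w\|^2_{L^2(M\times\T)}$. Let $E_{\rm loc}$ be the space-time integral of $|\D w|^2$ over the disc of radius $4x_0$. The energy identity gives $E\ls\|\mathcal F\|_0E_{\rm loc}^{1/2}$.

Since $w$ has mean zero and $\D_\theta=\eps D-\eps\D_t$, integration along $D$ gives
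\begin{equation}\label{poinc}
\sup_t\|w\|_{L^2}\ls\eps\sup_t\big(\|Dw\|_{L^2}+\|D\D_tw\|_{L^2}\big).
\end{equation}
In particular $\sup_t\|w\|_{L^2}\ls\eps\|\mathcal F\|_1$.

Let $0\le m_0\le1$ be an even bump function, equal to $1$ on $[-8,8]$, and set $m(z)=\int_0^{z/x_0}m_0$. Let $\varpi$ be a fixed cutoff, equal to $1$ near the grazing point and independent of $\nu$ near $\D K$. Define
\[
\mathcal X=\varpi\big(m(s)\D_s+m(\nu)\D_\nu\big),\qquad b_1=x_0m'(s)m'(\nu),\qquad b=\varpi\big(m'(s)+m'(\nu)\big)-b_1 .
\]
Then $\mathcal X$ is bounded and tangent to $\D K$, $\D_nb=0$, and $\operatorname{div}\mathcal X-b=b_1+O(1)$. Multiply $\Box w=\mathcal F$ by $\mathcal Xw+bw/2$ and integrate. No terms arise on $\D M$. The interior integrand is
\[
\nabla\mathcal X(\nabla w,\nabla w)+\tfrac12(\operatorname{div}\mathcal X-b)\big(|Dw|^2-|\nabla w|^2\big)-\tfrac14(\Delta b)w^2 .
\]
Because $b_1\le\min(m'(s),m'(\nu))$, this is at least $\frac12b_1|\D w|^2-C|\D w|^2-Cx_0^{-3}w^2$. On the disc, $b_1=1/x_0$. Including the term at $t=T'$, we obtain
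\[
x_0^{-1}E_{\rm loc}\ls E+\|\mathcal F\|_0E_{\rm loc}^{1/2}+\big(\eps^2x_0^{-3}+\eps x_0^{-1}\big)\|\mathcal F\|_1^2\ls\|\mathcal F\|_0E_{\rm loc}^{1/2}+x_0\|\mathcal F\|_1^2 .
\]
Hence $E_{\rm loc}^{1/2}\ls x_0\|\mathcal F\|_1$ and $E\ls x_0\|\mathcal F\|_1^2$. Apply this to $\Gamma^\alpha w$ and use \eqref{poinc} to get $\|\Gamma^\alpha w\|_0\ls x_0^{1/2}\|f\|_{|\alpha|+2}$. Spatial derivatives follow from \eqref{ell} and $\eps^2\Delta w=(\eps D)^2w-\eps f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: removal of $f_2$.} Let $w_1$ be given by Lemma \ref{local} with $f=-f_2$. Then $\|w_1\|_m\ls\eps^{25/40-\delta}$. Lemma \ref{sup} with $\varrho=\eps^{-6/40}$ gives $|w_1|_0\ls\eps^{1/20-\delta}$. By \eqref{interp}, $|w_1|_m\ls\eps^{1/20-2\delta}$. So $\tilde p=p+w_1$ satisfies
\[
\D_n\tilde p=0,\qquad |\tilde p|_m\ls1,\qquad \|\cM(\tilde p)\|_m\ls\eps^{1/2+\delta}.
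\]

\emph{Step 2: an approximate potential.} We use a normal form that is standard in nonlinear acoustics \cite{ABTT}. Put
\[
u=-\eps^2\D_\theta^{-1}\tilde p,\qquad \varphi_a=u+uDu .
\]
Then $\D_n\varphi_a=0$, $|\D\varphi_a|_m\ls\eps$ and $|\D^2\varphi_a|_m\ls1$. In the norms $\|\cdot\|_m$ we have $\Box u=O(\eps)$, and so
\[
\Box(uDu)=2Du\,D^2u-2\nabla u\cdot\nabla Du+O(\eps^2).
\]
The quadratic part of $\cE(\varphi_a)$ is $2\nabla u\cdot\nabla Du+\Pi''(1)Du\,D^2u+O(\eps^2)$, and the higher terms are $O(\eps^2)$. Therefore
\[
\cE(\varphi_a)=\Box u+\mu D\big((Du)^2\big)+O(\eps^2)=-\eps\D_\theta^{-1}\cM(\tilde p)+O(\eps^2)=O(\eps^{3/2+\delta}).
\]

For $t\le t_1$ the exact potential is that of the simple wave, $\varphi=-\int_x^{L_0}v_1\,dx'$. We have $I^\eps=I+O(\eps)$ and $I$ has mean zero. One integration by parts, together with Bernoulli's law, shows that $\varphi-\varphi_a$ and $\D(\varphi-\varphi_a)$ are $O(\eps^2)$ in $|\cdot|_m$ there. After a partition of unity in $t$ we may thus assume $\varphi_a=\varphi$ for $t\le t_1/2$, with the same bounds.

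\emph{Step 3: the energy estimate.} For fixed $\eps$, the local theory for \eqref{euler} (see \cite{Sc}) gives a smooth solution that depends smoothly on $\theta_0$. It continues as long as $\rho$ stays near $1$ and a sufficiently high Sobolev norm stays bounded. Put
\[
w=\eps^{-2}(\varphi-\varphi_a),\qquad W=\eps\D w .
\]
Suppose $|W|_1\le1$ on $(0,T'')$, where $t_1/2\le T''\le T'$, and take all norms over that interval. Write $\cE(\varphi)=g(\D\varphi)\cdot\D^2\varphi$. Then
\[
\eps\,g(\D\varphi)\cdot\D^2w=f:=-\eps^{-1}\cE(\varphi_a)-\eps^{-1}\big(g(\D\varphi_a+\eps W)-g(\D\varphi_a)\big)\cdot\D^2\varphi_a .
\]
Equivalently, $\eps\Box w=f+\mathcal G\cdot\eps\D W$, where $\mathcal G=\eps^{-1}(g(0)-g(\D\varphi))$ is a smooth function of $\eps$ and $\eps^{-1}\D\varphi_a+W$. Recall that $\eps D=\D_\theta+\eps\D_t$. Moser's inequalities give, for $|\alpha|\le m$,
\begin{equation}\label{moser}
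\|f\|_m+\|[\Gamma^\alpha,\mathcal G]\cdot\eps\D W\|_0+\|\eps\Box w\|_{m-1}\ls\|W\|_m+\eps^{1/2+\delta}.
\end{equation}

Up to first order terms, $g(\D\varphi)\cdot\D^2=(D+v\cdot\nabla)^2-c^2\Delta$, and the coefficients have bounded $\D$ derivatives. On $\D M$ we have $v\cdot n=0$ and $\D_n\Gamma^\alpha w=0$. The multiplier $(D+v\cdot\nabla)\Gamma^\alpha w$ therefore produces no boundary terms, and gives
\[
\|\Gamma^\alpha W(T'')\|_{L^2(M\times\T)}\ls\|W\|_m+\eps^{1/2+\delta},\qquad |\alpha|\le m .
\]

Spatial derivatives are recovered one at a time. For the component $\eps Dw$ we use $\eps\nabla(\eps Dw)=\eps D(\eps\nabla w)$. For the component $\eps\nabla w$ we use \eqref{ell} and $\eps^2\Delta w=\eps D(\eps Dw)-\eps^2\Box w$. This yields
\[
\|W\|_m\ls\sum_{|\alpha|\le m}\|\Gamma^\alpha W\|_0+\eps\|\eps\Box w\|_{m-1}.
\]
By \eqref{moser} the last term can be absorbed, up to $O(\eps^{3/2})$. Gronwall's lemma in $T''$ now gives, for every $m$ and for $\eps$ small depending on $m$,
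\begin{equation}\label{Wb}
\|W\|_m+\|\eps\Box w\|_{m-1}\ls\eps^{1/2+\delta}.
\end{equation}

\emph{Step 4: the pointwise estimate.} We use \eqref{Wb} for one large $m$, depending only on $\delta$. Write $w=\bar w+w^*$, where $\bar w$ is the mean in $\theta$. As in \eqref{poinc}, $\|w^*\|_{m-1}\ls\|W\|_m$. Lemma \ref{sup} with $\varrho=2$ gives $|w^*|_0\ls\eps^\delta$, and \eqref{interp} gives $|w^*|_2\ls\eps^{\delta/2}$.

The mean $\bar W=\eps(\D_t\bar w,\nabla\bar w)$ is controlled by the Neumann problem
\[
\eps\Delta\bar w=\D_t(\eps\D_t\bar w)-\overline{\eps\Box w}.
\]
By \eqref{Wb}, at each time $\|\bar W\|_{H^1(M)}\ls\eps^{1/2+\delta}$ and $\|\bar W\|_{H^2(M)}\ls\eps^{-1/2+\delta}$. Since $H^{3/2}(M)\subset L^\infty$, we get $|\bar W|_0\ls\eps^\delta$. By \eqref{interp}, $|\bar W|_1\ls\eps^{\delta/2}$.

Thus $|W|_1\ls\eps^{\delta/2}$, which improves the assumption of Step 3 for small $\eps$. By continuity the solution exists up to time $T'$, with $|\D\varphi|\ls\eps$ and $|\D^2\varphi|\ls1$. These are the first two bounds of the theorem.

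\emph{Step 5: the leading terms.} We have $\D\varphi=\D u+O(\eps^{1+\delta/2})$. The terms $q$, $p_\flat$ and $w_1$ are $O(\eps^\delta)$ in $|\cdot|_m$. Also $\eps\nabla r=-e\,\D_\theta r+O(\eps\beta^{-2})$. Together with \eqref{Pb}, this gives
\[
\eps^{-1}(\rho-1,v)=P\,(1,e_1)+r\,(1,e)+O(\eps^{\delta/2})
\]
uniformly on $M$. Set $\theta=t/\eps$.

At distance at least $d$ from $\bx_\pm$ we have $J\ge c(d)>0$. So Lemma \ref{refl} and \eqref{B0} give $r=p_r+O(\eps^{3\delta}+\beta^{1/2})$ there. At distance at least $d$ from $\Sigma_\pm$, the difference $P-Hp_i$ is negligible. This proves \eqref{outer}. In the region of \eqref{inner}, $P=P^\eps+P'=p_\pm+O(x_0^{1/16})$ by \eqref{conv} and \eqref{Pp}. The theorem follows with $\eta=\delta/2$.
\end{proof}

\end{document}
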